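# Cramér's theorem for degenerate U-statistics, and sharp thresholds for high-dimensional rank tests of independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the tail of a U-statistic of any order and any rank of degeneracy up to a factor $1+o(1)$, throughout the moderate deviation zone. We assume only Cramér's condition and that the leading form takes a positive value. The tail is equivalent to that of the limiting Wiener chaos in the classical zone $o(n^{1/6})$, which is optimal. Beyond that zone an analytic Cramér series appears. This answers a question of Drton, Han and Shi.

We then analyse their tests of independence of $p$ variables, based on maxima of Hoeffding's $D$, Blum–Kiefer–Rosenblatt's $R$ and Bergsma–Dassios–Yanagimoto's $\tau^*$. These tests were known to be valid for $\log p=o(n^{1/8-\delta})$. Within the range $\log p=o(n)$, we show that their size converges to the nominal level if and only if $\log p=o(n^{1/2})$. A corrected critical value works in the whole range, and the corrected tests attain the exact nonparametric minimax detection boundary $4\log p/n$.

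## 1. Introduction and results

### 1.1 Setting

Let $Z_1,Z_2,\dots$ be i.i.d. with law $P$ on a measurable space. Write $Pf=\int f\,dP$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(P^j)$.

For a symmetric kernel $H$ of order $j$, let $U_n(H)$ be its average over the $j$-subsets of $Z_1,\dots,Z_n$, and put $H[f]=\langle H,f^{\otimes j}\rangle$. The kernel is *canonical* if it integrates to zero in each variable.

Fix a centred symmetric kernel $h$ of order $m$, with Hoeffding decomposition
$$U_n:=U_n(h)=\sum_{l=k}^mU_n(F_l),\qquad F_l\text{ canonical},\quad F:=F_k\ne0 .$$
The integer $k\ge1$ is the *rank*. We set $F_{m+1}=0$.

Let $\xi$ be an isonormal Gaussian process on $L^2(P)$, with multiple Wiener–Itô integrals $I_j$. Then
$$W_n:=n^{k/2}U_n\ \Rightarrow\ \zeta:=I_k(F),$$
jointly with normalized sums [12], and $\zeta$ has no atoms [20]. We make two assumptions.

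**(C)** $|h(z_1,\dots,z_m)|\le b(z_1)\cdots b(z_m)$, where $b\ge1$ and $Pe^{cb}<\infty$ for some $c>0$.

**(N)** $\sup_{\|f\|\le1}F[f]=1$.

For $m=1$, (C) is Cramér's condition. It holds for every bounded kernel. Condition (N) is a choice of scale whenever the supremum is positive, which is automatic for odd $k$. For $k=2$ it says that the largest eigenvalue of $F$ is $1$.

The supremum in (N) is attained, by weak continuity on the unit ball. Let $M$ be the set of maximizers. Put $\theta(Q)=\int h\,dQ^m$, and write $\mathrm{KL}(Q)$ for relative entropy with respect to $P$.

### 1.2 Previous results

For sums, the Cramér–Petrov theorem [18, Ch. VIII] gives $\mathbb P(W_n>t)$ up to a factor $1+o(1)$ for $t=o(\sqrt n)$. It has analogues for nondegenerate U-statistics, where $k=1$; see [7], and [21] for recent studentized results.

For $k\ge2$, logarithmic asymptotics are known [2, 13, 14, 17], as are Bernstein-type inequalities [6, 16]. I know of two kinds of results on relative error, both in rank two.

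* Theorems on norms of sums in Hilbert and Banach spaces [3] reach the zone $o(n^{1/6})$. They cover V-statistics of order two with positive semidefinite trace-class kernels.
* Drton, Han and Shi [11, Thm 4.1] treat bounded kernels of any order whose eigenvalues are nonnegative and summable and whose eigenfunctions are uniformly bounded. They prove $\mathbb P(W_n>x)\sim\mathbb P(\zeta>x)$ for $x=o(n^\vartheta)$. If infinitely many eigenvalues are nonzero, then $\vartheta<1/3$ depends on their decay. They ask for the optimal range.

For $D$, $R$ and $\tau^*$ their exponent is $1/8-\delta$, which is still the exponent in use [19]. The chaos approximation for maxima in [9] allows general dependence and requires $\log p=o(n^{1/10})$. The other problem discussed in [11], the Bergsma–Dassios conjecture, was settled in [4, 15].

### 1.3 The tail theorems

The notation $\sim$ means that the ratio tends to one along every sequence satisfying the stated conditions.

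**Theorem 1.** Assume (C) and (N). There are $d\ge2$, a compact set $\Omega\subset S^{d-1}$, a continuous function $A>0$ on $\Omega$, and a function $J(r,u)$, real-analytic near $\{0\}\times\Omega$, with the following properties.

(a) As $t\to\infty$ and $t/\sqrt n\to0$,
$$\mathbb P(W_n>t^k)\sim t^{d-2}\int_\Omega A(u)\,e^{-t^2J(t/\sqrt n,\,u)}\,du,\tag{1}$$
$$\mathbb P(\zeta>t^k)\sim t^{d-2}\int_\Omega A(u)\,e^{-t^2J(0,u)}\,du.\tag{2}$$

(b) For all small $r>0$, $\ r^2\min_uJ(r,u)=\min\{\mathrm{KL}(Q):\theta(Q)\ge r^k\}$.

(c) For $0\le t=o(\sqrt n)$,
$$\frac{\mathbb P(W_n>t^k)}{\mathbb P(\zeta>t^k)}=(1+o(1))\exp\{O(t^3/\sqrt n)\}.$$
In particular the ratio tends to one for $t=o(n^{1/6})$. For every $k$, this range cannot be extended, even for bounded kernels.

The functions $J$ and $A$ are constructed in Sections 3–5. No nondegeneracy of the maximizers is assumed.

In rank two, $M$ is the unit sphere of the top eigenspace, and the result takes the classical form.

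**Theorem 2.** Assume (C), (N) and $k=2$. Let $\sigma$ be the uniform probability measure on $M$. There is a real-analytic function $\Psi$ on $(-r_0,r_0)\times M$, for some $r_0>0$, such that for $0\le t=o(\sqrt n)$,
$$\frac{\mathbb P(nU_n>t^2)}{\mathbb P(\zeta>t^2)}\sim\int_M\exp\Big\{\frac{t^3}{\sqrt n}\Psi\Big(\frac t{\sqrt n},f\Big)\Big\}\,\sigma(df),\qquad \Psi(0,f)=\frac{Pf^3}6+\frac{F_3[f]}2 .$$

Thus the optimal range asked for in [11] is $x=o(n^{1/3})$. The eigenvalues need not be summable or of one sign, and the eigenfunctions need not be bounded.

### 1.4 Independence testing

For a bivariate law with continuous margins and copula $C$, and for $w\in[0,1]$, put
$$\theta_w=\pi^4\int\{C(x_1,x_2)-x_1x_2\}^2\,\{w\,dC+(1-w)\,dx_1dx_2\}.$$
In the normalization of [11],
$$\theta_1=\pi^4D/30,\qquad\theta_0=\pi^4R/90,\qquad\theta_{1/3}=\pi^4\tau^*/54.$$

We observe $n$ independent copies of $(X_1,\dots,X_p)$, which has continuous margins. The null hypothesis $H_0$ is mutual independence. For each pair, let
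$$\hat\theta_{jl}=\pi^4\{w\hat D_{jl}/30+(1-w)\hat R_{jl}/90\}$$
be the U-statistic estimating $\theta_w$. For $w=1/3$ it equals $\pi^4\hat\tau^*_{jl}/54$ by [11, (6.1)].

The tests of [11] reject when $(n-1)\max_{j<l}\hat\theta_{jl}>x_{p,\alpha}$, where
$$x_{p,\alpha}=4\log p-\log\log p-\frac{\pi^4}{36}+\log\frac{\kappa_0^2}{8\pi}-2\log\log\frac1{1-\alpha},\qquad \kappa_0=\prod_{ij>1}\Big(1-\frac1{i^2j^2}\Big)^{-1/2}.$$
Define $\mathcal I_w(a)=\min\{\mathrm{KL}(Q):\theta_w(Q)\ge a\}$, with $P$ uniform on $[0,1]^2$.

**Theorem 3.** The function $\mathcal I_w$ extends analytically to a neighbourhood of $0$, with
$$\mathcal I_w(a)=\frac a2+c_wa^2+O(a^3),\qquad c_w=\frac3{16}-\frac{(2+3w)^2}{120}.$$
Let $p\to\infty$ and $\log p=o(n)$.

(a) If $\log p/\sqrt n\to L\in[0,\infty]$, the sizes of the three tests of [11] tend to $1-(1-\alpha)^{\Lambda}$, where
$$\Lambda=e^{L^2/3}\ \text{ for }D,\qquad \Lambda=e^{-37L^2/15}\ \text{ for }R,\qquad \Lambda=e^{-9L^2/5}\ \text{ for }\tau^*.$$

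(b) Let $a_{n,p}$ be the small positive solution of $2n\,\mathcal I_w(a)=x_{p,\alpha}$. The *corrected test*, which rejects when $\max_{j<l}\hat\theta_{jl}>a_{n,p}$, has size tending to $\alpha$.

So when $\log p\gg\sqrt n$, the size of the uncorrected $D$ test tends to one, and the sizes of the other two tend to zero. These directions agree with the simulations in [11, Table 2]. There, with $n=100$ and $p$ rising from 50 to 800, the size moves from 0.070 to 0.088 for $D$, from 0.042 to 0.021 for $R$, and from 0.047 to 0.032 for $\tau^*$.

**Theorem 4.** Let $p\to\infty$ and $\log p=o(n)$. Let $\mathcal A(c)$ consist of all laws on $\mathbb R^p$ with continuous margins and $\max_{j<l}\theta_w(X_j,X_l)\ge c\log p/n$.

(a) If $c>4$, the power of the corrected test tends to one uniformly over $\mathcal A(c)$.

(b) If $0<c<4$, the infimum over $\mathcal A(c)$ of the power of any test is at most its size plus $o(1)$.

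By comparison, [11] proves consistency for an unspecified large constant under a variance condition, and rate-optimality in the Gaussian copula model.

### 1.5 Method

We split the tail event into narrow cones, according to the direction of a finite-dimensional projection of the empirical measure. Each cone receives its own Cramér change of measure. Under that measure the cone and the likelihood ratio confine $d$ linear statistics to bounded windows. A local limit theorem handles these statistics, and the nonlinear remainder is controlled by a moment inequality.

Finite-dimensional reduction in Laplace asymptotics appears in Bolthausen [5]. Nikitin and Ponikarov [17] solve the entropy problem by analytic implicit functions. The Fourier argument in Lemma 4 is the classical one [8, Ch. 10].

## 2. A moment inequality

The next lemma is a variant of Borisov's inequality [6]. What matters for us is that its leading constant does not depend on the envelope.

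**Lemma 1.** Let $Q_n$ be laws with $\sup_nQ_ne^{c'b}<\infty$ for some $c'>0$. Let $H_n$ be symmetric $Q_n$-canonical kernels of order $j$ with $|H_n|\le Cb^{\otimes j}$, and let $q_n=o(n)$. Under $Q_n$, uniformly in $2\le q\le q_n$,
$$\|n^{j/2}U_n(H_n)\|_{L^q}\le\big(c_j\|H_n\|_{L^2(Q_n^j)}+o(1)\big)\,q^{j/2},$$
where $c_j$ depends only on $j$.

*Proof.* We may take $q$ to be an even integer. By decoupling and randomization [10, Thms 3.1.1 and 3.5.3], the left side is at most a constant depending only on $j$ times the $L^q$ norm of
$$n^{-j/2}\sum_{i_1,\dots,i_j\text{ distinct}}\epsilon^1_{i_1}\cdots\epsilon^j_{i_j}\,H_n(Z^1_{i_1},\dots,Z^j_{i_j}).$$
Here the $Z^a$ are independent samples and the $\epsilon^a_i$ are independent signs. Write $H_n=H'+H''$, where $H'=H_n\mathbf 1\{\max_ab(z_a)\le B\}$.

By the iterated Khinchine inequality, $H'$ contributes at most $q^{j/2}\|n^{-j}\sum H'^2\|_{L^{q/2}}^{1/2}$. The variable $n^{-j}\sum H'^2$ has mean at most $\|H_n\|^2_{L^2(Q_n^j)}$ and bounded differences $C_B/n$. Its $L^{q/2}$ norm therefore exceeds its mean by at most $C_B\sqrt{q/n}$.

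An even moment of a Rademacher chaos is a polynomial in the chaos coefficients, and this polynomial has nonnegative coefficients. So we may replace $H''$ by its majorant $Cb^{\otimes j}\sum_a\mathbf 1\{b(z_a)>B\}$ and add the diagonal terms. Each of the resulting $j$ sums factorizes into independent linear sums. By Bernstein's inequality, $H''$ contributes at most
$$Cn^{-j/2}\big(\delta_B\sqrt{nq}+q\big)\big(\sqrt{nq}+q\big)^{j-1},$$
where $\delta_B\to0$ as $B\to\infty$. Let $n\to\infty$ and then $B\to\infty$. ∎

## 3. The changes of measure

Adjoining an independent uniform variable to each $Z_i$ changes neither $U_n$ nor the entropy minimum in Theorem 1(b). So we may assume that the space $L_0^2$ of centred functions in $L^2(P)$ is infinite-dimensional.

Fix a small $\varepsilon>0$. Choose a subspace $E\subset L^2_0$ of bounded functions, of finite dimension $d\ge2$, whose orthogonal projection $\Pi$ satisfies
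$$\|F^\flat\|\le\varepsilon,\qquad F^\flat:=F-F_E,\quad F_E:=\Pi^{\otimes k}F.$$

**Convention on constants.** Constants denoted $K$ depend only on $m$ and $\|F\|$, and not on $\varepsilon$ or $E$. We take $\varepsilon$ small in terms of finitely many such constants. Constants $c$, $C$ and $O(\cdot)$ may depend on $P,h,b,\varepsilon,E$.

Write $\Pi^\perp=1-\Pi$. For a unit vector $u\in E$, let $\Pi_u$ be the projection onto $E\ominus u:=E\cap u^\perp$. Put
$$\Omega=\{u\in E:\|u\|=1,\ F[u]\ge\tfrac12\},\qquad\Theta_r[f]=\sum_{l=k}^mr^{l-k}F_l[f].$$
Then $\theta((1+rf)P)=r^k\Theta_r[f]$ for $f\in L^2_0$.

Let $\mathcal B$ be the Banach space of centred functions with norm $\|g/b\|_\infty$. Since $|F_l|\le Cb^{\otimes l}$, the $L^2$-gradient $\nabla\Theta_r[f]$ is a continuous polynomial map from $\mathbb R\times L^2_0$ to $\mathcal B$. Since $\|b^l\|\le C^ll!$, the map
$$T_r(g)=r^{-1}\big(e^{rg}/Pe^{rg}-1\big),\qquad T_0(g)=g,$$
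is analytic from a neighbourhood of $\{0\}\times\mathcal B$ to $L^2_0$.

**Lemma 2.** There is an analytic map $(r,u)\mapsto(f,\beta,\eta)\in L^2_0\times\mathbb R\times E$, defined near $\{0\}\times\Omega$, such that, with $\gamma=\beta\nabla\Theta_r[f]$, $g=\gamma+\eta$ and $s=\langle f,u\rangle$,
$$f=T_r(g),\qquad\Theta_r[f]=1,\qquad\Pi f=su,\qquad\eta\perp u.\tag{3}$$
At $r=0$ and for $u\in\Omega$, we have $\frac12<s\le\|f\|<\frac52$ and $\beta=\|f\|^2/k$.

Put $Q_{r,u}=(1+rf)P$ and $J(r,u)=r^{-2}\mathrm{KL}(Q_{r,u})$. Then $J$ is analytic and $J(0,u)=\|f\|^2/2\ge\frac12$. Equality holds exactly at the points $u(f_*)=\Pi f_*/\|\Pi f_*\|$ with $f_*\in M$. These are interior points of $\Omega$, and
$$\partial_rJ(0,u(f_*))=-\tfrac16Pf_*^3-\tfrac1kF_{k+1}[f_*].\tag{4}$$

*Proof.* **The solution at $r=0$.** Let $F[u]>0.4$. On the unit ball of $L^2_0\ominus E$ consider the map
$$v\mapsto\frac{\Pi^\perp\nabla F[u+v]}{\langle\nabla F[u+v],u\rangle}=\frac{\Pi^\perp\nabla F^\flat[u+v]}{kF[u]+\langle\nabla F^\flat[u+v],u\rangle}.$$
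It is bounded by $K\varepsilon$ and is $K\varepsilon$-Lipschitz. So it has a unique fixed point $v$, which is continuous in $u$. Set
$$s=F[u+v]^{-1/k},\quad f=s(u+v),\quad\beta=\frac s{\langle\nabla F[f],u\rangle},\quad\eta=f-\beta\nabla F[f].$$
Then $\eta\in E\ominus u$, so (3) holds. Since $\eta\perp f$, Euler's identity gives $\|f\|^2=\beta k$. By (N), $\|f\|\ge1$. The remaining bounds follow from $\|v\|\le K\varepsilon$ and $F[u]\ge\frac12$.

**Continuation in $r$.** Write the last two equations of (3) as the single equation $\Pi_uf+\langle\eta,u\rangle u=0$ in $E$. At $r=0$, the derivative of the system in $(f,\beta,\eta)$ is the identity plus a compact operator. So it is invertible if it is injective.

An element $(f',\beta',\eta')$ of its kernel satisfies
$$f'=\beta\nabla^2F[f]f'+\beta'\nabla F[f]+\eta',\qquad f'\perp\nabla F[f],\qquad\Pi_uf'=0,\qquad\eta'\in E\ominus u.$$
Thus $f'$ is orthogonal to $f=\beta\nabla F[f]+\eta$. Hence $\|\Pi f'\|=|\langle f',v\rangle|\le K\varepsilon\|f'\|$. Pairing the first equation with $f'$ and using $F=F_E+F^\flat$ gives
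$$\|f'\|^2=\beta\langle\nabla^2F[f]f',f'\rangle\le K\varepsilon\|f'\|^2.$$
So $f'=0$. Pairing with $u$ then gives $\beta'=0$, and hence $\eta'=0$. The analytic implicit function theorem and compactness give the required solution, which is locally unique.

**The entropy.** We have $J=\langle f,g\rangle-r^{-2}\log Pe^{rg}$, which is analytic. Since $\|f-g\|=O(r)$,
$$J=\tfrac12\|f\|^2-\tfrac r6Pg^3+O(r^2).$$
If $J(0,u)=\frac12$, then $f\in M$ and $u=u(f)$.

Conversely, let $f_*\in M$. Then $\nabla F[f_*]=kf_*$, so $\|\Pi^\perp f_*\|\le K\varepsilon$ and $F[u(f_*)]\ge1-K\varepsilon$. The vector $\Pi^\perp f_*/\|\Pi f_*\|$ is the fixed point above, so $f=f_*$ at $(0,u(f_*))$. Differentiating $\Theta_r[f]=1$ there gives $k\langle f_*,\partial_rf\rangle+F_{k+1}[f_*]=0$. This proves (4). ∎

## 4. The probability of a narrow cone

From now on $t\to\infty$ and $r=t/\sqrt n\to0$. Thus $\{W_n>t^k\}=\{U_n>r^k\}$.

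Define $\Phi(z)\in E$ by $\langle\Phi(z),e\rangle=e(z)$ for $e\in E$. Put
$$S=\sum_{i\le n}\Phi(Z_i),\qquad y=\frac S{nr},\qquad U^\flat=U_n-U_n(F_E).$$
We have the deterministic estimate
$$r^{-k}U_n(F_E)=F[y]+O(t^{-2})\qquad\text{on }\{\|y\|\le3\}.\tag{5}$$
To see this, expand the sum over distinct indices by Möbius inversion over the partitions of $\{1,\dots,k\}$. The partition into singletons gives $F[S]$. Any other partition has $a\le k-2$ singletons and at most $(k-a)/2$ further blocks. Since $\Phi$ is bounded, it contributes $O((nr)^an^{(k-a)/2})=O((nr)^kt^{-2})$.

For $u\in\Omega$, put $\rho=\langle y,u\rangle$ and
$$\mathcal E_u=\{U_n>r^k,\ \ \|y\|\le3,\ \ \rho>0,\ \ t^2\|\Pi_uy\|\le\rho\}.$$

**Proposition 3.** There is a continuous function $A_0>0$ on $\Omega$ such that
$$t^de^{t^2J(r,u)}\,\mathbb P(\mathcal E_u)\to A_0(u)\qquad\text{uniformly in }u\in\Omega.$$

It suffices to prove convergence to a positive finite number $A_0(u_\infty)$ along any sequence with $u\to u_\infty$. Continuity and uniformity then follow from compactness. Fix such a sequence and write $Q=Q_{r,u}$. The subscript $\infty$ denotes values at $(0,u_\infty)$.

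### Step 1. Change of measure

Define the $E$-valued function $\psi=(\gamma-Q\gamma)u+\Pi_u\Phi$. By (3), $Q\psi=0$. Put
$$V=r\sum_{i\le n}\psi(Z_i)=V_0u+V',\qquad V'=t^2\Pi_uy .$$
The log-likelihood ratio is
$$\ell:=\log\frac{dQ^n}{dP^n}=t^2J(r,u)+V_0+\langle\eta,V'\rangle.$$
Therefore
$$t^de^{t^2J(r,u)}\,\mathbb P(\mathcal E_u)=t^d\,\mathbb E_Q\big[e^{-V_0-\langle\eta,V'\rangle};\ \mathcal E_u\big].\tag{6}$$

Let $\pi_j$ denote $Q$-centring in each of $j$ variables. Let $F_lf^{l-j}$ denote $F_l$ integrated against $f\,dP$ in $l-j$ of its variables. Since $F_l$ is $P$-canonical and $Q=(1+rf)P$, its Hoeffding decomposition under $Q$ is
$$U_n(F_l)=\sum_{j=0}^l\binom ljr^{l-j}\,U_n\big(\pi_j(F_lf^{l-j})\big).$$
Summing over $l$ gives
$$\beta t^2(r^{-k}U_n-1)=V_0+\Delta,\qquad V_0=tX_1,\qquad\Delta=\sum_{j=2}^mt^{2-j}X_j,\tag{7}$$
where
$$X_j=n^{j/2}U_n(H_j),\qquad H_j=\beta\sum_{l\ge\max(j,k)}\binom ljr^{l-k}\,\pi_j(F_lf^{l-j}).$$

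Define $H_j^\flat$, $X_j^\flat$ and $\Delta^\flat$ in the same way, with $F_k$ replaced by $F^\flat$. Then
$$\beta t^2r^{-k}U^\flat=\beta t^2(1-F[su])+tX_1^\flat+\Delta^\flat,\tag{8}$$
$$V_0=\beta t^2\langle\nabla F_E[su],\,y-su\rangle+tX_1^\flat.\tag{9}$$
All these kernels are $Q$-canonical and bounded by $Cb^{\otimes j}$. Since $dQ/dP\to1$ in $L^2(P)$,
$$\|H_j^\flat\|_{L^2(Q^j)}\le K\varepsilon+o(1).\tag{10}$$

### Step 2. Local estimates

Let $N=\mathbb R\gamma_\infty+(E\ominus u_\infty)$, with orthogonal projection $\Pi_N$. Since $\langle\gamma_\infty,u_\infty\rangle=s_\infty>0$, the space $N$ has dimension $d$. Hence $\operatorname{Cov}_Q\psi$ has a nonsingular limit. Let $p_\infty$ be the density at $0$ of the centred Gaussian law with this limiting covariance.

For a ball $B\subset E$, define the finite measure $\nu_B=t^dQ^n(\,\cdot\cap\{V\in B\})$.

**Lemma 4.**

(i) The total mass of $\nu_B$ is at most $C$, uniformly over balls of any fixed radius.

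(ii) For kernels $H$ as in Lemma 1, uniformly over such balls and over $2\le q\le80t^2$,
$$\|n^{j/2}U_n(H)\|_{L^q(\nu_B)}\le C^{1/q}\big(2^{j/2}c_j\|H\|_{L^2(Q^j)}+o(1)\big)q^{j/2}.$$

(iii) Fix $B$ and finitely many bounded $e_a\in L^2_0$. Put $\xi_{n,a}=n^{-1/2}\sum_i(e_a(Z_i)-Qe_a)$. The image of $\nu_B$ under $(V,\xi_n)$ converges weakly to
$$p_\infty\mathbf 1_B(v)\,dv\ \otimes\ \mathrm{Law}\big(\xi(e_a-\Pi_Ne_a)\big)_a .$$

*Proof.* Fix a vector $\lambda$ and a number $R$. For $\tau\in E$ with $\|\tau\|\le Rt$, the variable $\langle\tau,V\rangle/t+\lambda\cdot\xi_n$ is a sum of $n$ centred i.i.d. terms $G$. They satisfy $\mathbb EG^2=o(1)$ and
$$n\mathbb EG^2\ge c\|\tau\|^2-C,\qquad n\mathbb E|G|^3\le Cn^{-1/2}(1+\|\tau\|)^3=o(1+\|\tau\|^2).$$
Using $|\mathbb Ee^{iG}|\le1-\mathbb EG^2/2+\mathbb E|G|^3/6$, we obtain
$$\big|\mathbb E_Qe^{i\langle\tau,V\rangle/t+i\lambda\cdot\xi_n}\big|\le Ce^{-c\|\tau\|^2}\qquad(\|\tau\|\le Rt).\tag{11}$$

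Choose a strictly positive integrable function $\chi(v)=\int\hat\chi(\tau)e^{i\langle\tau,v\rangle}d\tau$ with $\hat\chi$ continuous and compactly supported. A product of factors $(\sin^2x+\sin^2\sqrt2x)/x^2$ will do. Bounding $\mathbf 1_B$ by a multiple of a translate of $\chi$ and applying (11) proves (i). The same bound holds when $V$ is summed over only $\lfloor n/2\rfloor$ observations.

For (ii), $U_n(H)$ is the average of the U-statistics of all subsamples of size $\lceil n/2\rceil$. Given such a subsample, the conditional probability of $\{V\in B\}$ is at most $Ct^{-d}$. Apply Jensen's inequality and Lemma 1.

For (iii), fix $\tau_0\in E$. By (11), the central limit theorem and dominated convergence,
$$\begin{aligned}t^d\,\mathbb E_Q\big[\chi(V)e^{i\langle\tau_0,V\rangle+i\lambda\cdot\xi_n}\big]&=\int\hat\chi(\tau/t-\tau_0)\,\mathbb E_Qe^{i\langle\tau,V\rangle/t+i\lambda\cdot\xi_n}\,d\tau\\&\to(2\pi)^d\hat\chi(-\tau_0)\,p_\infty\,e^{-\|(1-\Pi_N)\sum_a\lambda_ae_a\|^2/2}.\end{aligned}$$
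Lévy's continuity theorem gives weak convergence of the $\chi$-weighted measures. Now restrict to $B$ and divide by $\chi$. ∎

### Step 3. Large values of $|V_0|$ are negligible

We show that $\{|V_0|>v_*\}$ contributes at most $Ce^{-v_*}+o(1)$ to (6), for every large integer $v_*$.

On $\mathcal E_u$ we have $\|V'\|\le3$. So $e^{-\langle\eta,V'\rangle}\le C$, and restricting $V_0$ to a unit interval confines $V$ to a ball of radius $5$. Summing Lemma 4(i) over unit intervals handles $V_0>v_*$.

Next suppose $V_0<-20t^2$. Since $J\le25/8+o(1)$, we then have $\ell<-16t^2$ on $\mathcal E_u$. Since $\|g\|^2\le25/4+o(1)$, Markov's inequality gives
$$\mathbb P(\ell<-16t^2)\le e^{-16t^2}(Pe^{rg}\,Pe^{-rg})^n\le e^{-9t^2}=o(t^{-d}e^{-t^2J}).$$

It remains to treat $-20t^2\le V_0<-v_*$. We use an elementary inequality:
$$z\ge0\ \text{ and }\ z^k-1\ge x\quad\Longrightarrow\quad k(z-1)\ge x-kx^2.\tag{12}$$
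This is clear for $x\le-1$. Otherwise $z\ge z_0:=(1+x)^{1/k}$, and $x-k(z_0-1)=(z_0-1)\sum_{i<k}(z_0^i-1)\le kx^2$.

Put $z=\rho/s$ and $\kappa=\beta F[su]$. By Lemma 2, $\kappa\ge1/K$. On $\mathcal E_u$ we have $y=\rho u+O(t^{-2})$. Hence (5), (8) and (9) give
$$0<\kappa t^2(z^k-1)+tX_1^\flat+\Delta^\flat+C,\qquad V_0\ge\kappa t^2k(z-1)+tX_1^\flat-C.$$
Apply (12) with $x=-(tX_1^\flat+\Delta^\flat+C)/(\kappa t^2)$. The terms linear in $X_1^\flat$ cancel, and we obtain, on $\mathcal E_u$,
$$-V_0\le C+Y,\qquad Y:=|\Delta^\flat|+K(X_1^\flat)^2+K(\Delta^\flat/t)^2.\tag{13}$$

Choose a constant $q_0\ge2$ with $C^{1/q_0}\le2$ in Lemma 4(ii). By (10), for balls of radius $5$ and $q_0\le q\le80t^2$,
$$\|X_1^\flat\|_{L^q(\nu_B)}\le K\varepsilon\sqrt q,\qquad\|\Delta^\flat\|_{L^q(\nu_B)}\le K\varepsilon q.$$
Therefore $\|Y\|_{L^q(\nu_B)}\le K\varepsilon q$ for $q_0\le q\le40t^2$.

Let $v$ be an integer in $[v_*,20t^2]$. On $\mathcal E_u\cap\{-v-1\le V_0\le-v\}$, (13) forces $Y\ge v/2$. Taking $q=2v$ gives
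$$\nu_B(Y\ge v/2)\le(4K\varepsilon)^{2v}\le e^{-2v}.$$
So this slice contributes at most $Ce^{-v}$ to (6). Summing over $v$ proves the claim.

### Step 4. The limit

Fix a ball $B$. By Lemma 4(ii), $y\to s_\infty u_\infty$ and $\Delta-X_2\to0$ in $L^2(\nu_B)$. Also $H_2$ converges in $L^2(P^2)$ to
$$H_\infty=\beta_\infty\binom k2Ff_\infty^{k-2},$$
read as $0$ if $k=1$.

Choose a symmetric kernel $H^\delta=\sum c_{aa'}e_a\otimes e_{a'}$, with finitely many bounded $e_a\in L_0^2$, such that $\|H^\delta-H_\infty\|\le\delta$. By Lemma 4(ii), $X_2$ is within $C\delta+o(1)$ of $nU_n(\pi_2H^\delta)$ in $L^2(\nu_B)$. Applying the same bound with $j=1$ to the diagonal terms gives
$$nU_n(\pi_2H^\delta)=\sum c_{aa'}\big(\xi_{n,a}\xi_{n,a'}-\langle e_a,e_{a'}\rangle\big)+o(1)\quad\text{in }L^2(\nu_B).$$

Now use Lemma 4(iii) and let $\delta\to0$. The image of $\nu_B$ under $(V,\Delta)$ converges weakly to $p_\infty\mathbf 1_B\,dv\otimes\mathrm{Law}(\Delta_\infty)$, where
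$$\Delta_\infty=I_2\big((1-\Pi_N)^{\otimes2}H_\infty\big)-\operatorname{tr}(\Pi_NH_\infty).$$

By (7), $U_n>r^k$ is equivalent to $V_0+\Delta>0$. On $\{|V_0|\le v_*\}$, the integrand of (6) is a bounded function of $(V,\Delta,y)$, and it is continuous almost everywhere for the limit measure. Pass to the limit, and then let $v_*\to\infty$ using Step 3. Since $\int e^{-v_0}\mathbf 1\{v_0+\Delta>0\}\,dv_0=e^\Delta$, the quantity (6) converges to
$$A_0(u_\infty)=p_\infty\ \mathbb Ee^{\Delta_\infty}\int_{v'\in E\ominus u_\infty,\ \|v'\|\le s_\infty}e^{-\langle\eta_\infty,v'\rangle}\,dv'.$$
This number is positive, and it is finite by Step 3. Proposition 3 follows. ∎

## 5. Proof of Theorem 1

**(a)** We first discard the irrelevant directions. Bernstein's inequality and a finite net give, for each fixed $a>0$,
$$\mathbb P(\|y\|\ge a)\le e^{-(a^2/2-o(1))t^2}.$$
Lemma 1 with $q=t^2$ gives $\|r^{-k}U^\flat\|_{L^q}\le K\varepsilon+o(1)$. Hence $\mathbb P(|r^{-k}U^\flat|>0.1)\le e^{-t^2}$.

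Suppose that $U_n>r^k$, $\|y\|\le3$ and $|r^{-k}U^\flat|\le0.1$. Then $F[y]\ge0.8$ by (5). If also $F[y/\|y\|]\le2/3$, then $\|y\|^k\ge1.2$. Consequently the event
$$\mathcal G=\{U_n>r^k,\ \ 0<\|y\|\le3,\ \ F[y/\|y\|]>2/3\}$$
satisfies
$$\mathbb P(\{U_n>r^k\}\setminus\mathcal G)\le e^{-(1/2+c)t^2}\quad\text{for some }c>0.\tag{14}$$

For $y\neq0$, the unit vectors $u$ with $\rho>0$ and $t^2\|\Pi_uy\|\le\rho$ form a spherical cap. Its area is $\mathrm{cap}_t\sim v_{d-1}t^{-2(d-1)}$, where $v_{d-1}$ is the volume of the unit ball of $\mathbb R^{d-1}$. On $\mathcal G$ this cap lies inside $\Omega$ for large $t$. By Fubini's theorem,
$$\mathrm{cap}_t\,\mathbb P(\mathcal G)\le\int_\Omega\mathbb P(\mathcal E_u)\,du\le\mathrm{cap}_t\,\mathbb P(U_n>r^k).$$

Set $A=A_0/v_{d-1}$. By Lemma 2, the right side of (1) is at least $e^{-(1/2+o(1))t^2}$, so the error (14) is negligible. Proposition 3 now gives (1).

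The caps shrink to points. So the same argument gives, for each continuous $\omega>0$ on the sphere,
$$\mathbb E\big[\omega(S/\|S\|);\,W_n>t^k,\,S\ne0\big]\sim t^{d-2}\int_\Omega\omega(u)A(u)e^{-t^2J(r,u)}du.\tag{15}$$

These relations hold along all admissible sequences. Hence for every $\delta>0$ there are $t_\delta$ and $r_\delta>0$ such that the ratios lie within $1\pm\delta$ whenever $t\ge t_\delta$ and $r\le r_\delta$. Fixing $t\ge t_\delta$ and letting $n\to\infty$ proves (2). It also proves the Gaussian version of (15), in which $r=0$ and $(W_n,S/\sqrt n)$ is replaced by its weak limit $(\zeta,\Xi)$.

**(b)** Put $I(r)=r^2\min_uJ(r,u)$. For small $r$, the minimum is attained in the interior of $\Omega$. The uniformity just noted then gives $n^{-1}\log\mathbb P(U_n>r^k)\to-I(r)$ for each small fixed $r>0$.

Suppose $\mathrm{KL}(Q)<\infty$, so that $Qb<\infty$, and suppose $\theta(Q)>r^k$. The law of large numbers under $Q$, applied to $U_n$ and to the log-likelihood ratio, gives
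$$\liminf n^{-1}\log\mathbb P(U_n>r^k)\ge-\mathrm{KL}(Q).$$
So $\mathrm{KL}(Q)\ge I(r)$. By continuity of $I$, this extends to $\theta(Q)\ge r^k$. Equality is attained by some $Q_{r,u}$.

**(c)** For $t\to\infty$, use (1), (2) and $|J(r,u)-J(0,u)|\le Cr$. For bounded $t$, use weak convergence.

For optimality, take $h=\varphi^{\otimes k}$ with $\varphi$ bounded, $P\varphi=0$, $P\varphi^2=1$ and $P\varphi^3>0$. If $k$ is odd, then $M=\{\varphi\}$. If $k$ is even, then $M=\{\pm\varphi\}$ and $J(0,\cdot)$ is even. In either case, every neighbourhood of $u(\varphi)$ carries asymptotically at least the fraction $c_0=\min A/(2\max A)$ of the integral in (2).

By (4), at $t=an^{1/6}$ the ratio has lower limit at least $c_0\exp(a^3P\varphi^3/6)$. This exceeds one for large $a$. ∎

## 6. Proof of Theorem 2

For bounded $t$ the claim follows from weak convergence, so let $t\to\infty$.

Let $E_1$ be the top eigenspace of $F$, with dimension $\mu$ and projection $\Pi_1$. The rest of the spectrum lies below some $\lambda<1$. The map $f\mapsto u(f)$ is a diffeomorphism from $M$ onto the unit sphere $M'$ of $\Pi E_1$.

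At $r=0$ we have $F[f]=1$ and $\Pi f=su$. Therefore
$$J(0,u)-\tfrac12=\tfrac12\big(\|f\|^2-F[f]\big)\ge\tfrac{1-\lambda}2\|f-\Pi_1f\|^2\ge c\operatorname{dist}(u,M')^2.$$
So the Hessian of $J(0,\cdot)$ is positive definite in the directions normal to $M'$.

For small $r$ and $f\in M$, the restriction of $J(r,\cdot)$ to a small normal disc at $u(f)$ thus has a unique, nondegenerate minimum. Call its value $J_1(r,f)$. By the implicit function theorem, $J_1$ is analytic. Write $J_1=\frac12-r\Psi$. Then (4) gives the stated value of $\Psi(0,f)$.

Laplace's method in the $d-\mu$ normal directions turns the right side of (15) into
$$(1+o(1))\ t^{\mu-2}\int_M\omega(u(f))\,A_1(f)\,e^{-t^2J_1(r,f)}\,\sigma(df),$$
where $A_1>0$ is continuous and does not depend on $\omega$, $r$ or $t$. The same holds in the Gaussian case, with $r=0$. It remains to show that $A_1$ is constant.

Write $\zeta=\|\xi_1\|^2+\zeta'$ and $\Xi=\Pi\xi_1+\Xi'$, where $\xi_1$ is standard Gaussian in $E_1$ and is independent of $(\zeta',\Xi')$. Since $\lambda<1$, we have $\mathbb Ee^{a\zeta'}<\infty$ for some $a>\frac12$. Conditioning on $\zeta>t^2$ multiplies the law of $(\zeta',\Xi')$ by the density
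$$\frac{\mathbb P(\|\xi_1\|^2>t^2-\zeta'\mid\zeta')}{\mathbb P(\zeta>t^2)}\le C(1+e^{a\zeta'}).$$
So under this conditioning $(\zeta',\Xi')$ stays tight and $\|\xi_1\|\to\infty$, while $\xi_1/\|\xi_1\|$ remains exactly uniform.

The conditional law of $\Xi/\|\Xi\|$ therefore tends to the image of $\sigma$ under $u(\cdot)$. By the Gaussian version of (15), it also tends to the image of the normalized measure $A_1\sigma$. Hence $A_1$ is constant. Taking $\omega=1$ finishes the proof. ∎

## 7. Proofs of Theorems 3 and 4

Let $P$ be uniform on $[0,1]^2$. We use the following facts from [11, Prop. 2.1 and Examples 2.1–2.3].

* The kernel $h$ of $\hat\theta_{jl}$ is bounded and rank-based. Under $P$ it has rank two, with
$$F=\sum_{i,j\ge1}(ij)^{-2}\varphi_{ij}\otimes\varphi_{ij},\qquad\varphi_{ij}=2\cos(i\pi x_1)\cos(j\pi x_2).$$
* Under $H_0$, the $\hat\theta_{jl}$ are distribution-free and pairwise independent. Each is independent of the family indexed by the pairs disjoint from $\{j,l\}$.

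Thus (C) and (N) hold, with $b$ constant, and $M=\{\pm\varphi\}$ where $\varphi=\varphi_{11}$.

### The rate function

Take $E$ to be spanned by the $\varphi_{ij}$ with $i,j$ below a large bound. The reflection $x_1\mapsto1-x_1$ preserves $P$, $E$ and $\theta_w$, and it sends $\varphi$ to $-\varphi$. By local uniqueness in Lemma 2, $J_1(r,\varphi)=J_1(r,-\varphi)$.

For $k=2$, the system (3) is also invariant under $(r,u,f,\eta)\mapsto(-r,-u,-f,-\eta)$. So $J_1(r,\varphi)$ is even in $r$.

By Theorem 1(b), $\mathcal I_w(r^2)=r^2J_1(r,\varphi)$. Hence $\mathcal I_w$ is analytic near $0$.

Conditioning on $\zeta'$ as in Section 6 gives the classical tail formula
$$\mathbb P(\zeta>x)\sim\mathbb Ee^{\zeta'/2}\ \mathbb P(\chi_1^2>x),\qquad\mathbb Ee^{\zeta'/2}=\kappa_0e^{-\pi^4/72}.$$
So Theorem 2 yields, under $H_0$, for $x\to\infty$ and $x=o(n)$,
$$\mathbb P(n\hat\theta_{12}>x)\sim\kappa_0\sqrt{\frac2{\pi x}}\ \exp\Big\{-\frac{\pi^4}{72}-n\,\mathcal I_w(x/n)\Big\}.\tag{16}$$

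### The coefficient $c_w$

The relative entropy of a law is that of its copula plus those of its margins, while $\theta_w$ depends only on the copula. So the minimizing measure $Q_{r,u}$ has uniform margins. On the branch through $u=\varphi$, its density is analytic in $r$ with values in $L^\infty$. It therefore has the form
$$1+s\varphi+v,\qquad s=r+O(r^2),\quad v=\sum_{ij>1}v_{ij}\varphi_{ij},\quad\|v\|_\infty=O(r^2).$$

We evaluate $\theta_w$ and $\mathrm{KL}$ for any density of this form. Put $G_f(x)=\pi^2\int_0^{x_1}\int_0^{x_2}f$. With $f=s\varphi+v$, we have $\theta_w=F[f]+w\int G_f^2f$. The identities
$$G_\varphi^2=(1-\cos2\pi x_1)(1-\cos2\pi x_2),\qquad G_\varphi\varphi=\sin2\pi x_1\sin2\pi x_2,$$
$$\varphi^2=(1+\cos2\pi x_1)(1+\cos2\pi x_2)$$
give
$$\int G_\varphi^2\varphi=\int\varphi^3=0,\qquad\int G_\varphi^2v=\int\varphi^2v=\frac{v_{22}}2,\qquad\int G_\varphi\varphi\,G_v=\frac{v_{22}}8,\qquad\int\varphi^4=\frac94.$$
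Using $(1+x)\log(1+x)=x+x^2/2-x^3/6+x^4/12+O(x^5)$, we obtain
$$\theta_w=s^2+\sum\frac{v_{ij}^2}{(ij)^2}+\frac{3w}4s^2v_{22}+O(r^5),$$
$$\mathrm{KL}=\frac{s^2}2+\frac12\sum v_{ij}^2-\frac14s^2v_{22}+\frac3{16}s^4+O(r^5).$$
Hence
$$\mathrm{KL}-\frac{\theta_w}2=\frac12\sum\Big(1-\frac1{(ij)^2}\Big)v_{ij}^2-\frac{2+3w}8s^2v_{22}+\frac3{16}s^4+O(r^5).$$
The main terms are at least $c_ws^4$, with equality for $v=\frac2{15}(2+3w)s^2\varphi_{22}$. Applying this to the minimizer gives a lower bound on $\mathcal I_w$, and the equality case gives a matching upper bound. This proves the expansion of $\mathcal I_w$. In particular,
$$c_1=-\tfrac1{48},\qquad c_0=\tfrac{37}{240},\qquad c_{1/3}=\tfrac9{80}.$$

### Sizes

For a threshold $a$, let $\lambda=\binom p2\mathbb P(\hat\theta_{12}>a)$ under $H_0$. As in [11], the Chen–Stein bound [1, Thm 1] gives
$$\big|\mathbb P(\max\hat\theta_{jl}\le a)-e^{-\lambda}\big|\le C\lambda^2/p.$$
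Pairwise independence and Chebyshev's inequality also give $\mathbb P(\max\hat\theta_{jl}\le a)\le1/\lambda$. So the size tends to $1-e^{-\lim\lambda}$ whenever $\lim\lambda$ exists in $[0,\infty]$.

If $na\sim4\log p$, then (16) gives
$$\lambda\sim\log\frac1{1-\alpha}\cdot\exp\{x_{p,\alpha}/2-n\,\mathcal I_w(a)\}.$$
For $a=a_{n,p}$ the exponent is zero, which proves (b). For $a=x_{p,\alpha}/(n-1)$ the exponent is $-(16c_w+o(1))(\log p)^2/n+o(1)$, which proves (a). Theorem 3 follows. ∎

### Proof of Theorem 4

**(a)** We first show that nonnegativity of $\theta_w$ makes the variance condition of [11] automatic.

Let $Q$ have continuous margins. Put
$$\theta=\theta_w(Q),\qquad\bar h(z)=\int h(z,\cdot)\,dQ^{m-1}-\theta,\qquad\delta=(2^m\|h\|_\infty)^{-1}.$$
Then $(1-\delta\bar h)Q$ is a probability law with continuous margins. Expanding in $\delta$,
$$0\le\theta_w\big((1-\delta\bar h)Q\big)\le\theta-m\delta\,Q\bar h^2+2^m\|h\|_\infty\delta^2\,Q\bar h^2=\theta-(m-1)\delta\,Q\bar h^2.$$
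Hence $Q\bar h^2\le C\theta$. So $\operatorname{Var}_Q(n\hat\theta)\le C(n\theta+1)$, uniformly in $Q$.

Now take a pair with $n\theta\ge c\log p$, where $c>4$. Since $na_{n,p}\sim4\log p$, Chebyshev's inequality gives
$$\mathbb P(\hat\theta\le a_{n,p})\le\frac{C(n\theta+1)}{(n\theta-na_{n,p})^2}=O(1/\log p)$$
uniformly over $\mathcal A(c)$.

**(b)** Put $s^2=c\log p/n$. For a pair $e=\{j,l\}$, consider the density $1+s\varphi(x_j,x_l)$ on $[0,1]^p$. It has $\theta_w(X_j,X_l)=s^2$, so it belongs to $\mathcal A(c)$. Let $L_e$ be the likelihood ratio of the sample against the uniform law, and let $\mathbb E_0$ denote expectation under the uniform law.

Under the alternative $e$, $\log L_e$ has mean $(c/2+o(1))\log p$ and variance $O(\log p)$. Fix $c'\in(c/2,2)$ and put $L'_e=L_e\mathbf 1\{L_e\le p^{c'}\}$. Then
$$\mathbb E_0L'_e\to1,\qquad\mathbb E_0L_e'^2\le p^{c'},\qquad\mathbb E_0L'_eL'_{e'}\le\mathbb E_0L_eL_{e'}=1\quad(e\ne e').$$
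So the average of the $L'_e$ over the $\binom p2$ pairs tends to one in $L^2$. It follows that the average of the $L_e$ tends to one in $L^1$.

The mixture of these alternatives is therefore at total variation distance $o(1)$ from a null law. This proves (b). ∎

## References

1. R. Arratia, L. Goldstein, L. Gordon. Two moments suffice for Poisson approximations: the Chen–Stein method. *Ann. Probab.* 17 (1989).
2. L. Baringhaus, R. Grübel. Efficiency of pattern-based independence test. arXiv:2605.12296.
3. V. Bentkus. On large deviations in Banach spaces. *Theory Probab. Appl.* 31 (1986). V. Bentkus, A. Račkauskas. On probabilities of large deviations in Banach spaces. *Probab. Theory Related Fields* 86 (1990).
4. W. Bergsma, A. Dassios. Bergsma–Dassios sign covariance with ties: a nonnegative decomposition and sharp bounds. arXiv:2609.06529.
5. E. Bolthausen. Laplace approximations for sums of independent random vectors, I and II. *Probab. Theory Related Fields* 72 (1986) and 76 (1987).
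6. I. S. Borisov. Approximation of distributions of von Mises statistics with multidimensional kernels. *Siberian Math. J.* 32 (1991).
7. Yu. V. Borovskikh, N. C. Weber. Large deviations of U-statistics, I and II. *Lithuanian Math. J.* 43 (2003).
8. L. Breiman. *Probability*. Addison-Wesley, 1968.
9. L. Cai, Q. Hu. Approximation theorems for high-dimensional canonical U-statistics: Gaussian chaos and phase transition. arXiv:2609.20529.
10. V. H. de la Peña, E. Giné. *Decoupling: From Dependence to Independence*. Springer, 1999.
11. M. Drton, F. Han, H. Shi. High-dimensional consistent independence testing with maxima of rank correlations. *Ann. Statist.* 48 (2020). arXiv:1812.06189.
12. E. B. Dynkin, A. Mandelbaum. Symmetric statistics, Poisson point processes, and multiple Wiener integrals. *Ann. Statist.* 11 (1983).
13. P. Eichelsbacher, U. Schmock. Rank-dependent moderate deviations of U-empirical measures in strong topologies. *Probab. Theory Related Fields* 126 (2003).
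14. L. Ge, H. Sang, Q.-M. Shao. Self-normalized moderate deviations for degenerate U-statistics. arXiv:2501.03915.
15. S. Grünewald, L. Huang. Bergsma–Dassios sign covariance characterises independence for arbitrary real-valued bivariate laws. arXiv:2608.30331.
16. P. Major. On a multivariate version of Bernstein's inequality. *Electron. J. Probab.* 12 (2007).
17. Ya. Yu. Nikitin, E. V. Ponikarov. Rough large deviation asymptotics of Chernoff type for von Mises functionals and U-statistics. *Amer. Math. Soc. Transl. Ser. 2*, 203 (2001).
18. V. V. Petrov. *Sums of Independent Random Variables*. Springer, 1975.
19. H. Shi. A note on the finite-exceedance dependence principle for sum–maximum asymptotic independence. arXiv:2611.03351.
20. I. Shigekawa. Derivatives of Wiener functionals and absolute continuity of induced measures. *J. Math. Kyoto Univ.* 20 (1980).
21. W. Wu, B. Yang, W.-X. Zhou, X. Guo. Cramér-type moderate deviations for high-dimensional U-statistics. arXiv:2612.09435.
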